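\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\upshape(\roman*)}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\PR}{PR}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}

\title{Weighted partition rank and Strassen's spectra over every field}
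\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Christandl, Lysikov and Zuiddam proved a minimax correspondence between the asymptotic weighted slice ranks and the quantum functionals of complex tensors. We extend it from slices to arbitrary bipartitions of the legs, and from the complex numbers to every field.
\begin{itemize}
\item Over every field and in every order, the asymptotic partition rank exists as a limit. It equals the minimum of a family of universal spectral points indexed by distributions on non-crossing bipartitions. Over finite fields the same formula gives the asymptotic analytic rank.
\item The weighted correspondence holds over every field for a class of weightings that includes all weighted slice ranks. In characteristic zero it also holds for all supermodular weightings.
\end{itemize}
We show that some uncrossing condition on the weights is necessary.
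\end{abstract}

\section{Introduction}

Slice rank and partition rank \cite{Nas} of large Kronecker powers give bounds in extremal combinatorics and obstructions in algebraic complexity. Strassen's theory \cite{Str} studies such powers through \emph{universal spectral points}. These are the functions on tensors that are monotone under restriction, additive under direct sum, multiplicative under Kronecker product, and equal to $N$ on the unit tensor $\ang N$.

Christandl, Lysikov and Zuiddam \cite{CLZ} linked the two subjects. Over $\C$, they expressed the asymptotic weighted slice ranks and the quantum functionals of \cite{CVZ} as optimizations over each other. For tensors of order at least four, partition rank raises a new difficulty: its bipartitions cross, and the corresponding isotypic projections do not commute. Moreover, its applications are mostly over finite fields, where there are no such projections. In this paper we:
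\begin{itemize}
\item construct, over every field, spectral points for all non-crossing families of bipartitions,
\item prove that these determine the asymptotic partition rank over every field,
\item extend the minimax correspondence to weighted partition ranks.
\end{itemize}

\textbf{Notation.} A tensor is an element of $V=V_1\otimes\dots\otimes V_k$, with $k\ge2$ finite-dimensional \emph{legs} over a field $K$. We put $V_B=\bigotimes_{i\in B}V_i$. Logarithms are binary. Operations on real vectors, such as $2^{ny}r$ and $y-\eps$, are coordinatewise.

\subsection{Weighted partition rank}

A \emph{cut} $b$ is a partition of the legs into two nonempty sides. We name a cut by either side, and write $\rk_b$ for the rank of the flattening along it. Two cuts \emph{cross} if each side of one meets both sides of the other. A family with no crossing pair is \emph{laminar}.

\begin{definition}[Weighted partition rank]
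Let $\cD(r)$ be the set of tensors $\sum_bT_b$ with $\rk_bT_b\le r_b$ for all cuts $b$. A \emph{weighting} is a function $\xi\ge0$ on cuts with maximum $1$. Put
\[
\PR_\xi(T)=\min\Bigl\{\sum_{b\in\supp\xi}r_b^{1/\xi_b}\Bigm| T\in\cD(r),\ r_b=0\text{ if }\xi_b=0\Bigr\},\qquad
G_\xi(T)=\limsup_{n\to\infty}\PR_\xi(T^{\otimes n})^{1/n}.
\]
\end{definition}

The weighting $\xi=1$ gives the partition rank $\PR$. Weightings supported on the singleton cuts $\{j\}$ give the weighted slice ranks of \cite{CLZ}.

For a set of legs $E$, let $\kappa_E(b)=1$ if $E$ meets both sides of $b$, and $\kappa_E(b)=0$ otherwise.

\begin{definition}[Admissible and supermodular weightings]
A function on cuts is \emph{constructible} if it arises from a zero function by repeating the following steps:
\begin{itemize}
\item raise the value of a singleton cut;
\item add a leg, and give both extensions of each cut the value of that cut;
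\item split a leg in two, and keep the value of each cut, with the two new legs on the same side.
\end{itemize}
In the last two steps all other cuts get the value $0$. A weighting is \emph{admissible} if it equals $\max\{0,\xi^0-\sum_Ec_E\kappa_E\}$ with $\xi^0$ constructible and all $c_E\ge0$.

A weighting $\xi$ is \emph{supermodular} if, whenever $A$ and $B$ are sides of crossing cuts of positive weight, the cuts $A\cap B$ and $A\cup B$ have positive weight and $\xi_A+\xi_B\le\xi_{A\cap B}+\xi_{A\cup B}$.
\end{definition}

The following weightings are admissible.
\begin{itemize}
\item \textbf{Partition rank.} Add the legs one at a time, each followed by its singleton cut. Leaving out some of these singletons gives the family of cuts that separate a given set of legs.
\item \textbf{All weightings with laminar support}, and so all weighted slice ranks. Indeed, no cut of a laminar family separates an inclusion-minimal side. Grouping that side into one leg turns its cut into a singleton, and we can induct.
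\item \textbf{Planar partition rank}, which uses only the cyclic intervals. Take $\xi^0=3$ and subtract $\kappa_E$ for each edge $E$ of the $k$-cycle.
\end{itemize}

\subsection{Laminar functionals}

\begin{definition}[Laminar functionals]
For a probability distribution $\theta$ on cuts, put $\rk_\theta=\prod_{b\in\supp\theta}\rk_b^{\theta_b}$ and
\[
c_\theta(T)=\min\Bigl\{\sum_l\rk_\theta T_l\Bigm| T=\sum_lT_l\Bigr\},\qquad
F_\theta(T)=\lim_{n\to\infty}c_\theta(T^{\otimes n})^{1/n},\qquad f_\theta=\log F_\theta .
\]
Let $\Theta$ be the set of distributions with laminar support, and let $\Theta(\xi)=\{\theta\in\Theta\mid\supp\theta\subseteq\supp\xi\}$.
\end{definition}

The limit exists because $c_\theta$ is submultiplicative.

\begin{theorem}\label{thm:spectral}
Over every field, $F_\theta$ is a universal spectral point for every $\theta\in\Theta$.
\end{theorem}

Over $\C$ these are the upper quantum functionals of \cite{CVZ} (Proposition~\ref{prop:cvz}), and there the theorem is due to Vrana and Zuiddam \cite{VZ}. We follow their plan of alternately grouping legs and interpolating with a flattening rank.

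\subsection{The minimax correspondence}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $T$ be a nonzero tensor over any field $K$. Suppose that $\xi$ is admissible, or that $\xi$ is supermodular and $K$ has characteristic zero. Then the limsup defining $G_\xi(T)$ is a limit, and
\begin{equation}\label{eq:main}
G_\xi(T)=\min_{\theta\in\Theta(\xi)}F_\theta(T)^{1/\ang{\theta,\xi}} .
\end{equation}
Conversely, over any field and for every $\theta\in\Theta$,
\[
F_\theta(T)=\max_\xi G_\xi(T)^{\ang{\theta,\xi}} .
\]
This maximum is over all weightings, and it is attained by one with laminar support.
\end{theorem}

For $K=\C$ and singleton cuts this is the main theorem of \cite{CLZ}. The singleton case has since been developed further. Sakabe, Do\u gan and Walter \cite{SDW} identified the quantum functionals with Strassen's upper support functionals. Alman, Li and Pratt \cite{ALP} treated weights on two legs over arbitrary fields. Barez \cite{Bar} determined asymptotic slice rank over arbitrary fields and related its weighted version to the support functionals; see also \cite{YG}. Theorems~\ref{thm:spectral} and~\ref{thm:main} contain the conjecture of \cite{CLZ} on quantum functionals over other fields, but our concern is with the cuts that are not singletons.

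\subsection{Asymptotic partition rank and analytic rank}

Consider the equation $T(x_1,\dots,x_{k-1},\cdot)=0$. The \emph{geometric rank} $\mathrm{GR}(T)$ is the codimension of its solution set over $\overline K$. For finite $K$, the \emph{analytic rank} $\mathrm{AR}(T)$ is $-\log_{|K|}$ of the density of its solutions.

\begin{corollary}\label{cor:pr}
For every tensor over every field,
\[
\lim_{n\to\infty}\PR(T^{\otimes n})^{1/n}=\lim_{n\to\infty}\mathrm{GR}(T^{\otimes n})^{1/n}=\min_{\theta\in\Theta}F_\theta(T).
\]
Over finite fields this also equals $\lim_n\mathrm{AR}(T^{\otimes n})^{1/n}$. The common value is supermultiplicative, superadditive, and unchanged by field extension.
\end{corollary}

Over $\C$, the laminar quantum functionals were known to bound the asymptotic partition rank from above. The question of equality is recorded in \cite{BCFLN}.

\subsection{The range of weightings}

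A family of cuts is \emph{uncrossable} (cf.\ \cite{WGMV}) if, for all crossing members $A,B$, it contains $A\cap B$ and $A\cup B$, or it contains $A\setminus B$ and $B\setminus A$.

\begin{proposition}\label{prop:sharp}
Fix a field, and let $\xi$ be the indicator of a nonempty family $\cF$ of cuts. If \eqref{eq:main} holds for all $T$, then $\cF$ is uncrossable. For $k\le4$ the converse holds.
\end{proposition}

We do not know whether the converse holds for $k\ge5$. Nor do we know whether \eqref{eq:main} holds for all supermodular weightings in positive characteristic.

\subsection{Organization of the paper}

Section~\ref{sec:basic} contains the upper bound in \eqref{eq:main} and a symmetrization lemma valid in every characteristic. Section~\ref{sec:spectral} proves Theorem~\ref{thm:spectral}. The lower bound is proved for admissible weightings in Section~\ref{sec:adm}, and by a different method for supermodular weightings in Section~\ref{sec:super}. Section~\ref{sec:minimax} deduces the remaining statements.

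\section{Basic properties and symmetrization}\label{sec:basic}

\subsection{Basic properties}

\begin{lemma}\label{lem:basic}
Let $\theta,\theta'$ be any distributions on cuts, and let $T\neq0$.
\begin{enumerate}
\item $F_\theta$ is monotone and submultiplicative, and $F_\theta(S+T)\le F_\theta(S)+F_\theta(T)$. Also $F_\theta(T^{\otimes n})=F_\theta(T)^n$ and $1\le F_\theta(T)\le\rk_\theta T$.
\item $T^{\otimes n}$ is a sum of $n^{O(1)}$ tensors, each with $\rk_\theta\le2c_\theta(T^{\otimes n})$.
\item $|f_\theta(T)-f_{\theta'}(T)|\le\|\theta-\theta'\|_1\log\dim V$. If $\theta\ge\alpha\theta'$ with $\alpha>0$, then $f_\theta(T)\ge\alpha f_{\theta'}(T)$.
\item $F_\theta(T)$ is unchanged by field extension.
\item $G_\xi(T)^{\ang{\theta,\xi}}\le F_\theta(T)$ for every weighting $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $c_\theta$ is monotone, subadditive and submultiplicative. For the sum, expand $(S+T)^{\otimes n}$.

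(ii) In an optimal decomposition, merge the terms with the same vector $(\lfloor\log\rk_b\rfloor)_b$. Since $\sum_b\theta_b=1$, this at most doubles the cost.

(iii) The flattening ranks of a nonzero term of $T^{\otimes n}$ lie between $1$ and $(\dim V)^n$. For the second claim use also $\sum_lw_l^\alpha\ge(\sum_lw_l)^\alpha$.

(iv) By the Nullstellensatz, a decomposition of $T^{\otimes n}$ with given rank bounds over some extension exists over an extension $K'$ of finite degree $e$. Apply a $K$-linear retraction $K'\to K$ to the entries of its $m$th power. Ranks grow by at most the factor $e$. Let $m\to\infty$.

(v) By (iii) we may assume $\supp\theta\subseteq\supp\xi$. Define $R$ by $R^{\ang{\theta,\xi}}=2c_\theta(T^{\otimes n})$. Each term in (ii) has $\rk_b\le R^{\xi_b}$ for some $b\in\supp\theta$. So $\PR_\xi(T^{\otimes n})\le n^{O(1)}R$.
\end{proof}

Part (v) is the upper bound in \eqref{eq:main}. We give the matching lower bound a name.

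\begin{definition}[Exact weightings]\label{def:exact}
A weighting $\xi$ is \emph{exact} over $K$ if the following holds. Let $T\ne0$ and $\gamma\ge0$ satisfy $f_\theta(T)\ge\gamma\ang{\theta,\xi}$ for all $\theta\in\Theta$, and let $\eps>0$. Then for all large $n$ we have $T^{\otimes n}\notin\cD(2^{n(\gamma\xi-\eps)})$, where only the cuts in $\supp\xi$ may be used.
\end{definition}

\subsection{Symmetrization on one leg}

Let $Q$ be a representation of a finite group $\Gamma$ over $K$. Call $Q$ \emph{$s$-large} if
\[
\dim\Hom_\Gamma(X,Q\otimes_KK')\le\dim X/s
\]
for every extension field $K'$ and every finite-dimensional $K'\Gamma$-module $X$. In that case $Q^{\otimes m}$ is $s^m$-large for $\Gamma^m$, because $\Hom_{\Gamma\times\Gamma'}(X,Q\otimes Q')=\Hom_\Gamma(\Hom_{\Gamma'}(X,Q')^*,Q)$.

The next statement replaces Schur--Weyl duality. We prove it in Appendix~\ref{app}.

\begin{proposition}\label{prop:large}
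Let $K$ be algebraically closed and let $W$ be a finite-dimensional $K$-vector space. There is $\beta_n=2^{o(n)}$, $\beta_n\ge1$, such that for every $s>0$ the $\Sym_n$-module $W^{\otimes n}$ has a submodule of dimension at most $\beta_ns$ with $s$-large quotient.
\end{proposition}

Once a leg $j$ is fixed, $T_{n,s}$ denotes the image of $T^{\otimes n}$ under this quotient of $V_j^{\otimes n}$. It is an $\Sym_n$-invariant tensor. The proof of the following lemma is in the spirit of results on almost invariant subspaces \cite{KP}.

\begin{lemma}\label{lem:sym}
Let $\Gamma$ act on the legs of a tensor $U\ne0$ and fix $U$. Suppose that leg $j$ of $U$ is an $s$-large module $Q$. Let $S$ be a tensor over an extension field, with $S\otimes U=R+R'$ and $\rk_jR\le u$. Then $S=S_0+S_1$, where $\rk_jS_0\le3u/s$ and $S_1\otimes U$ is a sum of $p=\lceil2\log\dim Q\rceil+1$ restrictions of $R'$.
\end{lemma}

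\begin{proof}
Let $A$ be leg $j$ of $S$, and let $Z\subseteq A\otimes Q$ be the image of the $j$th flattening of $R$. The function
\[
X\mapsto\mathbb E_{g\in\Gamma}\dim(X\cap gZ)-\tfrac12\dim X
\]
is supermodular on subspaces of $A\otimes Q$. So it has a largest maximizer $X$, which is $\Gamma$-invariant. The maximum is nonnegative, so $\dim X\le2u$.

By maximality, for each $X'\supseteq X$ there is a $g$ such that $(X'\cap(gZ+X))/X$ has at most half the dimension of $X'/X$. Starting from $X'=Z+X$, we find $g_1,\dots,g_p$ such that $X_p=\bigcap_l(g_lZ+X)$ satisfies $\dim(X_p/X)\le u/(\dim Q)^2$.

The natural map $A^*\to\Hom_\Gamma(X,Q)$ has rank at most $2u/s$. Hence $X\subseteq A'\otimes Q$ with $\dim A'\le2u/s$. Each further vector requires at most $\dim Q$ further dimensions of $A$, and $s\le\dim Q$. Thus $X_p\subseteq A_0\otimes Q$ with $\dim A_0\le3u/s$.

Let $\pi$ be a projection of $A$ with kernel $A_0$, and put $S_1=\pi S$. The map $\pi\otimes1$ vanishes on $\bigcap_lg_lZ$. It is therefore a sum of maps $\pi_l$ with $\pi_l(g_lZ)=0$. Then $S_1\otimes U=\sum_l\pi_lg_l(R+R')=\sum_l\pi_lg_lR'$.
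\end{proof}

\section{Laminar functionals over arbitrary fields}\label{sec:spectral}

By Lemma~\ref{lem:basic}(iv) we may take $K$ algebraically closed in this section. Let $\delta_j$ be the point mass at the cut $\{j\}$.

\begin{proposition}\label{prop:interp}
Suppose that $\varphi=F_{\theta'}$ is a universal spectral point. Let $\theta_t=(1-t)\theta'+t\delta_j$ for $0<t<1$, and let $T\ne0$.
\begin{enumerate}
\item $F_{\theta_t}$ is a universal spectral point.
\item $s^t\varphi(T_{n,s})^{1-t}\le O(n)F_{\theta_t}(T)^n$ uniformly in $s$. For some $s$ with $2^{-o(n)}\le s\le2^{O(n)}$, the left side is at least $2^{-o(n)}F_{\theta_t}(T)^n$.
\item Suppose that $f_{\theta_t}(T)\ge ta+(1-t)c$ for all $t\in(0,1)$, and let $\eps>0$. Then $\varphi(T_{n,s})\ge2^{n(c-\eps)}$ for $s=2^{n(a-\eps)}$ and all large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\cE(u,v)=\{R+R'\mid\rk_jR\le u,\ \varphi(R')\le v\}$. By construction,
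\begin{equation}\label{eq:in}
T^{\otimes n}\in\cE(\beta_ns,\varphi(T_{n,s})).
\end{equation}
If $S=\sum_lS_l\notin\cE(u,v)$, then $\sum_l\min\{\rk_jS_l/u,\rk_{\theta'}S_l/v\}>1$. A minimum is at most a weighted geometric mean, so
\begin{equation}\label{eq:cost}
S\notin\cE(u,v)\quad\Longrightarrow\quad c_{\theta_t}(S)\ge u^tv^{1-t}.
\end{equation}

Let $M(T)$ be the set of $(a,c)\in\R^2$ for which there is an $n\ge1$ such that
\[
S\notin\cE(u,v)\quad\Longrightarrow\quad S\otimes T^{\otimes n}\notin\cE(2^{na}u,2^{nc}v)\qquad\text{for all $S$ and all $u,v>0$.}
\]
Such implications compose. Hence $M(T)$ has convex closure, and $M(T)+M(T')\subseteq M(T\otimes T')$. The set $M(T)$ is downward closed and contains $0$. Since $\ang1\notin\cE(\frac12,\frac12)$, each $(a,c)\in M(T)$ satisfies
\begin{equation}\label{eq:out}
T^{\otimes n}\notin\cE(2^{na-O(1)},2^{nc-O(1)})\qquad\text{for all }n.
\end{equation}
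In particular $M(T)$ is bounded above. Let $\mu=\sup_{M(T)}(ta+(1-t)c)$. By \eqref{eq:cost} and \eqref{eq:out}, $f_{\theta_t}(T)\ge\mu$.

Suppose $T_{n,s}\ne0$. By Lemma~\ref{lem:sym} and the multiplicativity of $\varphi$, if $S\otimes T^{\otimes n}\in\cE(u,v)$ then $S\in\cE(3u/s,\,pv/\varphi(T_{n,s}))$, where $p=O(n)$. This gives a point of $M(T)$, and so
\[
s^t\varphi(T_{n,s})^{1-t}\le O(n)2^{n\mu}.
\]

Next, write $T^{\otimes n}=R_l+R_l'$ as in \eqref{eq:in} with $s=2^l$. Let $l_0$ be the largest integer with $\beta_n2^{l_0}<1$, so that $R_{l_0}=0$. Let $l_1=\lceil n\log\dim V_j\rceil$. Then
\[
T^{\otimes n}=R'_{l_1}+\sum_{l_0\le l<l_1}(R_{l+1}-R_l),\qquad R_{l+1}-R_l=R'_l-R'_{l+1}.
\]
Every tensor $R$ satisfies $F_{\theta_t}(R)\le(\rk_jR)^t\varphi(R)^{1-t}$. To see this, shrink leg $j$ to dimension $\rk_jR$ and apply Lemma~\ref{lem:basic}(ii) to $\theta'$. Subadditivity now gives
\[
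F_{\theta_t}(T)^n\le2^{o(n)}\max_{l_0\le l\le l_1}2^{lt}\varphi(T_{n,2^l})^{1-t}.
\]
Thus $f_{\theta_t}(T)=\mu$, and (ii) follows.

(i) The formula $f_{\theta_t}=\mu$ shows that $F_{\theta_t}$ is supermultiplicative, and hence multiplicative. If $\ang N=R+R'$, then $R'$ restricts to $\ang{N-\rk_jR}$. So $\ang N\notin\cE(N/3,N/3)$, and \eqref{eq:cost} applied to powers gives $F_{\theta_t}(\ang N)=N$. Finally, $(S\oplus T)^{\otimes n}$ restricts to $\ang{\binom ni}\otimes S^{\otimes i}\otimes T^{\otimes(n-i)}$ for every $i$. This gives superadditivity.

(iii) By separation, $(a,c)$ lies in the closure of $M(T)$. Compare \eqref{eq:in} with \eqref{eq:out} for the point $(a,c)-\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Induct on $|\supp\theta|$, for all sets of legs at once. If the support is one cut $b$, then $F_\theta=\rk_b$. Otherwise group an inclusion-minimal side into a single leg $j$. This does not change $F_\theta$, and Proposition~\ref{prop:interp}(i) applies.
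\end{proof}

For $|E|\ge2$, let $\ang N_E$ be the unit tensor on the legs in $E$, with all other legs one-dimensional. Then
\begin{equation}\label{eq:unit}
f_\theta(\ang N_E)=\ang{\theta,\kappa_E}\log N\qquad(\theta\in\Theta).
\end{equation}
The upper bound is $F_\theta\le\rk_\theta$. For the lower bound, condition $\theta$ on $\kappa_E=1$, use Lemma~\ref{lem:basic}(iii), and apply Theorem~\ref{thm:spectral} on the legs $E$.

\begin{lemma}\label{lem:support}
Let $\tau$ be a laminar family, $\theta$ a distribution on $\tau$, and $T\ne0$. There is an $x\in\R^\tau_{\ge0}$ such that $\ang{\eta,x}\le f_\eta(T)$ for all distributions $\eta$ on $\tau$, with equality for $\eta=\theta$.
\end{lemma}

\begin{proof}
Induct on $|\tau|$; the case $|\tau|=1$ is trivial. By continuity and compactness we may assume $\supp\theta=\tau$. After grouping, $\theta=(1-t)\theta'+t\delta_j$ with $\theta'$ supported on the other cuts. Take $s$ as in the second part of Proposition~\ref{prop:interp}(ii), and take $x'$ for $T_{n,s}$ and $\theta'$ by induction.

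The vectors $x^{(n)}=(x',\log s)/n$ are bounded, their entries are at least $-o(1)$, and $\ang{\theta,x^{(n)}}\ge f_\theta(T)-o(1)$. The first part of Proposition~\ref{prop:interp}(ii) gives $\ang{\eta,x^{(n)}}\le f_\eta(T)+o(1)$ for each $\eta$ of full support. Any limit point works.
\end{proof}

\section{Admissible weightings over arbitrary fields}\label{sec:adm}

In this section $K$ is algebraically closed. To make an induction possible we prove more than exactness. We show that tensoring with powers of $Y$ raises the rank of \emph{every} tensor $S$, over every extension field, at the predicted rate.

\subsection{Schemes and gain}

Let $\cF=(\cF_1,\dots,\cF_a)$ be a list of families of cuts, and let $r\in\R_{\ge0}^a$. Let $\cD_\cF(r)$ be the set of tensors $\sum_i\sum_{b\in\cF_i}S_{i,b}$ with $\rk_bS_{i,b}\le r_i$. The summands must be defined over the field over which the tensor is considered.

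The list $\cF+j$ is $\cF$ followed by the family whose only cut is $\{j\}$. For a set $I$ of new legs, $\cF^I$ is obtained by replacing every cut by its $2^{|I|}$ extensions. A \emph{scheme} is a list obtained from an empty list by these two operations and by splitting legs. For $y\in\R^a$ put $y_b=\max\{y_i\mid b\in\cF_i\}$. Every constructible function has the form $b\mapsto y_b$, extended by zero, for some scheme and some $y>0$.

\begin{definition}[Gain]
A tensor $Y\ne0$ over $K$ has \emph{gain} $y\in\R^a$ on $\cF$ if, for every $\eps>0$ and all large $n$,
\[
S\notin\cD_\cF(r)\quad\Longrightarrow\quad S\otimes Y^{\otimes n}\notin\cD_\cF(2^{n(y-\eps)}r)
\]
holds for all $r\in\R^a_{>0}$ and all tensors $S$ over all extension fields of $K$.
\end{definition}

It is enough to find one $n$ for each $\eps$, because the implications compose and $S\otimes Y$ restricts to $S$.

\begin{theorem}\label{thm:gain}
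Let $\cF$ be a scheme and $Y\ne0$. Suppose that $f_\theta(Y)\ge\sum_b\theta_by_b$ for all $\theta\in\Theta$ supported on the cuts of $\cF$. Then $Y$ has gain $y$ on $\cF$.
\end{theorem}

\subsection{Generic contraction}

Write $S(z)$ for the contraction of leg $h$ of $S$ with a linear form $z$. The contraction is \emph{generic} if the coordinates of $z$ are new indeterminates. Differentiating a generic decomposition is an idea from \cite{AKZ,CM}. We use only decompositions over the rational function field itself, so inseparability does not arise. This is why the definition of gain allows all extension fields.

\begin{lemma}\label{lem:generic}
Let $S$ be a tensor over an infinite field $K'$, and let $\cF$ be any list on the legs other than $h$. If $S\in\cD_{\cF^h}(r)$, then every $S(z)$ lies in $\cD_\cF(2r)$. If the generic $S(z)$ lies in $\cD_\cF(r)$ over $K'(z)$, then $S\in\cD_{\cF^h}(r)$ over $K'$.
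\end{lemma}

\begin{proof}
The first claim is clear. For the second, note that $S=\sum_\alpha e_\alpha\otimes\partial_\alpha S(z)$, where $\partial_\alpha=\partial/\partial z_\alpha$. A summand $A(z)\otimes B(z)$ of rank one across a cut contributes
\[
\Bigl(\sum_\alpha e_\alpha\otimes\partial_\alpha A\Bigr)\otimes B+A\otimes\Bigl(\sum_\alpha e_\alpha\otimes\partial_\alpha B\Bigr).
\]
This is one term of rank at most one for each extension of the cut. Specialize $z$ to a $K'$-point at which no denominator vanishes.
\end{proof}

We may keep $h$ as a one-dimensional leg of $S(z)$. For the generic contraction, the lemma then gives
\begin{equation}\label{eq:generic}
S\notin\cD_{\cF^h}(r)\quad\Longrightarrow\quad S(z)\notin\cD_{\cF^h}(r/2).
\end{equation}

\subsection{Uncrossing}\label{sec:uncross}

Let $\cF=(\cG+j)^I$, where $\cG$ is a scheme and $I=I'\sqcup\{h\}$. The last family of $\cF$ consists of the sets $\{j\}\cup I''$ and $\{j,h\}\cup I''$ with $I''\subseteq I'$. Write $\cD(r,u,v)$ for the tensors that decompose with rank bounds $r$ on $\cG^I$, $u$ on the sets of the first kind, and $v$ on those of the second kind. Thus $\cD_\cF(r,u)=\cD(r,u,u)$.

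We compare $\cF$ with two schemes that use only cuts of $\cF$.
\begin{itemize}
\item Let $\cF'=(\cG^h+j)^{I'}$. Then $\cD_{\cF'}(r,u)=\cD(r,u,0)$.
\item Form $\cF''$ from $\cG+j$ by splitting $j$ into $j$ and $h$, appending $\{j\}$, and then adding the legs $I'$. Its decompositions form a subset $\cD''(r,u,v)\subseteq\cD(r,u,v)$. They use only those cuts of $\cG^I$ that keep $j$ and $h$ together.
\end{itemize}

\begin{lemma}\label{lem:uncross}
Let $U$ be a tensor over an infinite field, and let $w\ge2$. If $\rk_{\{j,h\}}U\le u$ and $U\in\cD(r,u,u/w)$, then $U\in\cD''(C\log w\cdot(r,u,u/w))$. Here $C$ depends only on $|I|$.
\end{lemma}

\begin{proof}
Contract the legs in $I'$ generically, and return at the end by Lemma~\ref{lem:generic}. This costs a constant factor, so we may assume $I'=\emptyset$.

Write $U=U'+U_j+U_{jh}$ with $U'\in\cD(r,0,0)$, $\rk_jU_j\le u$ and $\rk_{\{j,h\}}U_{jh}\le u/w$. Take a projection $\pi_0$ of $V_j$ of corank at most $u$ with $\pi_0U_j=0$. The flattening of $\pi_0U'=\pi_0U-\pi_0U_{jh}$ has an image $X\subseteq V_h\otimes V_j$ of dimension at most $2u$.

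Choose $Z\subseteq V_j$ to maximize $2\dim(X\cap(V_h\otimes Z))-\dim Z$. Then $\dim Z\le4u$. Let $\pi_1$ be a projection with kernel $Z$, and put $W=\pi_1\pi_0U'$ and $\bar X=\pi_1X$. Then
\[
W\in\cD(r,0,0),\qquad U-W=(1-\pi_1\pi_0)U+\pi_1\pi_0U_{jh}\in\cD''(0,5u,u/w).
\]
By the choice of $Z$, if $N\subseteq\bar X\cap(V_h\otimes Z')$ for subspaces $N$ and $Z'$, then $2\dim N\le\dim Z'$.

Given a subspace $X'\subseteq\bar X$, choose $z\in V_h^*$ so that $z\colon X'\to V_j$ has maximal rank. As in \cite{Fla}, every $z'\in V_h^*$ maps $\ker z$ into $z(X')$, since otherwise some $z+tz'$ would have larger rank. So $\ker z\subseteq V_h\otimes z(X')$, and therefore $\dim\ker z\le\frac12\dim X'$.

Repeat this $p=\lceil\log w\rceil+1$ times. We obtain $z_1,\dots,z_p$ whose common kernel $N\subseteq\bar X$ has dimension at most $u/w$. On $\bar X$, the identity is then a projection onto $N$ plus $\sum_l\phi_l\circ z_l$, for some linear maps $\phi_l\colon V_j\to V_h\otimes V_j$. Hence
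\[
W=W_0+\sum_l\phi_lW(z_l),\qquad\rk_{\{j,h\}}W_0\le u/w .
\]
Each $W(z_l)$ lies in $\cD_\cG(2r)$, so $\phi_lW(z_l)\in\cD''(2r,0,0)$. Altogether $U\in\cD''(2pr,5u,2u/w)$.
\end{proof}

\begin{lemma}\label{lem:two}
If $Y$ has gain $y=(y',\eta)$ on $\cF'$ and gain $(y',\eta,\eta)$ on $\cF''$, then $Y$ has gain $y$ on $\cF$.
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1)$. Let $c=2^{|I|}$, and let $D\ge2$ bound the dimension of the ambient space of $Y$. Choose $B\ge1$ with $cD2^{-B}\le2^{y_i-2\eps}$ for all $i$. For a large $n$ put
\[
L=2^{Bn},\qquad m=\lceil2B/\eps\rceil n,\qquad w=D^m.
\]
For $q=(r,u)$ write $\hat q=(r,u,u/w)$. Call $S$ \emph{heavy at $q$} if $S\notin\cD(\hat q)$.

\emph{Claim. If $S$ is heavy at $q$, then $S\otimes Y^{\otimes e}$ is heavy at $2^{e(y-3\eps)}q$ for $e=n$ or for $e=m$.}

Contract the legs $I'$ of $S$ generically. By \eqref{eq:generic}, the result is heavy at $q/c$. It is a restriction of $S$ over a larger field, and $c\le2^{\eps n}$. So it suffices to prove the claim with $2\eps$ in place of $3\eps$, for tensors $S$ whose legs in $I'$ are one-dimensional.

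\emph{Case 1: $S\notin\cD_\cF(q/L)$.} Contract leg $h$ generically. By \eqref{eq:generic}, $S(z)\notin\cD_{\cF'}(q/2L)$. The gain on $\cF'$ gives
\[
S(z)\otimes Y^{\otimes m}\notin\cD_{\cF'}(2^{m(y-\eps)}q/2L).
\]
Leg $h$ of this tensor has dimension at most $w$. Moving such a leg across a cut multiplies ranks by at most $w$. So in this format $\cD(\hat q_1)\subseteq\cD_{\cF'}(2q_1)$ for every $q_1$. It follows that $S(z)\otimes Y^{\otimes m}$, and hence $S\otimes Y^{\otimes m}$, is heavy at $2^{m(y-\eps)}q/4L$. This suffices, since $4L\le2^{\eps m}$.

\emph{Case 2: $S\in\cD_\cF(q/L)$.} The legs in $I'$ are one-dimensional, so
\[
S=S_0+S_1,\qquad S_0\in\cD(r/L,u/L,0),\qquad\rk_{\{j,h\}}S_1\le cu/L.
\]
As $S$ is heavy at $q$, we have $S_1\notin\cD''(\hat q/2)$. Put $q_1=(r_1,u_1)=2^{n(y-2\eps)}q$ and $U=S_1\otimes Y^{\otimes n}$. The gain on $\cF''$ gives
\[
U\notin\cD''(2^{\eps n-1}\hat q_1).
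\]
By the choice of $B$, we have $S_0\otimes Y^{\otimes n}\in\cD(\hat q_1)$ and $\rk_{\{j,h\}}U\le u_1$. Suppose that $S\otimes Y^{\otimes n}$ is not heavy at $q_1$. Then $U\in\cD(2\hat q_1)$, and Lemma~\ref{lem:uncross} gives $U\in\cD''(2C\log w\cdot\hat q_1)$. Since $\log w=O(n)$, this is a contradiction for large $n$. The claim is proved, for an $n$ that does not depend on $S$ or $q$.

Fix this $n$, and let $S\notin\cD_\cF(q)$. Then $S$ is heavy at $q$. Applying the claim repeatedly shows that $S\otimes Y^{\otimes N}$ is heavy at $2^{N(y-3\eps)-O(1)}q$ for every $N$. So it lies outside $\cD_\cF(2^{N(y-3\eps)-O(1)}q/w)$. The constants are independent of $S$ and $q$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:gain}]
For the empty scheme, $\cD_\cF=\{0\}$ and the statement is clear. Splittings performed after the last singleton was appended can be postponed to the end and then undone by grouping. So we may assume $\cF=(\cG+j)^I$. Write $y=(y',\eta)$. We induct lexicographically on $(\sum_i|\cF_i|,|I|)$.

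Suppose $I\ne\emptyset$. The scheme $\cF'$ of Section~\ref{sec:uncross} has fewer cuts than $\cF$. The scheme $\cF''$ has no more cuts than $\cF$, and has $I'$ in place of $I$. Both inherit the hypothesis on $Y$, so Lemma~\ref{lem:two} applies.

Suppose $I=\emptyset$. Fix $\eps>0$, and put $s=2^{n(\eta-\eps)}$ and $U=Y_{n,s}$. Since $\rk_jY\ge2^\eta$, we have $U\ne0$ for large $n$. Let $\theta'\in\Theta$ be supported on the cuts of $\cG$. A singleton crosses no cut, so the hypothesis applies to all $(1-t)\theta'+t\delta_j$. Apply Proposition~\ref{prop:interp}(iii) to a finite net of such $\theta'$, and use Lemma~\ref{lem:basic}(iii). This gives one $n$ for which
\[
f_{\theta'}(U)\ge n\sum_b\theta'_b(y'_b-2\eps)\qquad\text{for all such }\theta'.
\]
By induction, $U$ has gain $n(y'-2\eps)$ on $\cG$.

Now let $m$ be large, and suppose $S\otimes Y^{\otimes nm}\in\cD_\cF(r,u)$. Then also $S\otimes U^{\otimes m}\in\cD_\cF(r,u)$. Apply Lemma~\ref{lem:sym} with the group $\Sym_n^m$. We get $S=S_0+S_1$ with $\rk_jS_0\le3u/s^m$ and $S_1\otimes U^{\otimes m}\in\cD_\cG(O(nm)r)$. The gain of $U$ gives $S_1\in\cD_\cG(2^{-nm(y'-3\eps)}r)$. Hence $S\in\cD_\cF(2^{-nm(y-3\eps)}(r,u))$, as required.
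\end{proof}

\begin{corollary}\label{cor:adm}
Admissible weightings are exact over every algebraically closed field.
\end{corollary}

\begin{proof}
Let $\xi=\max\{0,\xi^0-\sum_Ec_E\kappa_E\}$, and let $T,\gamma,\eps$ be as in Definition~\ref{def:exact}. Fix an integer $e$ with $e\eps>2^k+1$, and put
\[
Y=T^{\otimes e}\otimes\bigotimes_{|E|\ge2}\ang{2^{\lceil e\gamma c_E\rceil}}_E .
\]
By Theorem~\ref{thm:spectral} and \eqref{eq:unit}, $f_\theta(Y)\ge e\gamma\ang{\theta,\xi^0}$ for all $\theta\in\Theta$. Apply Theorem~\ref{thm:gain} with $S=\ang1$ and $r=\frac12$. For large $m$ it shows that $Y^{\otimes m}\notin\cD(2^{m(e\gamma\xi^0-1)})$, using the cuts in $\supp\xi^0$.

Suppose $T^{\otimes n}\in\cD(2^{n(\gamma\xi-\eps)})$, using the cuts in $\supp\xi$. Let $m=\lfloor n/e\rfloor$. Then $Y^{\otimes m}$ decomposes on the same cuts, with ranks at most $2^{m(e\gamma\xi^0-e\eps+2^k)+O(1)}$. This is impossible for large $n$.
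\end{proof}

\section{Supermodular weightings over the complex numbers}\label{sec:super}

In this section $K=\C$, the legs carry inner products, $\xi$ is supermodular, and $\cF=\supp\xi$. Decompositions use only cuts in $\cF$. We represent each cut by its side avoiding leg $k$, so two members of $\cF$ are disjoint, nested or crossing. For crossing $A,B\in\cF$, apply supermodularity to $A$ and the complement of $B$. This shows that $A\setminus B,B\setminus A\in\cF$ and $\xi_A+\xi_B\le\xi_{A\setminus B}+\xi_{B\setminus A}$.

\subsection{An operator inequality}

Terms of low rank across crossing cuts may cancel to very high precision. The next lemma controls this by a scaling argument in the spirit of Kempf and Ness. We write $P_Z$ for the orthogonal projection onto $Z$.

\begin{lemma}\label{lem:op}
Let $r\in\R_{>0}^\cF$ satisfy $4|\cF|^2r_Ar_B\le r_{A\setminus B}r_{B\setminus A}$ for all crossing $A,B\in\cF$. Let $Z_B\subseteq V_B$ have dimension at most $r_B$, and put $Z=\sum_BZ_B\otimes V_{[k]\setminus B}$. Then there are operators $0\le\Delta_B\le1$ on $V_B$ with $\Tr\Delta_B\le2^{|\cF|}r_B$ and
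\[
P_Z\le4\sum_{B\in\cF}\Delta_B\otimes1 .
\]
\end{lemma}

\begin{proof}
\emph{Scaling.} A \emph{packing} of $E\subseteq[k]$ is a possibly empty set $\pi$ of disjoint members of $\cF$ inside $E$. Given operators $X_B\ge0$ on $V_B$, let $X_\pi=\bigotimes_{B\in\pi}X_B\otimes1$ on $V_E$, and let $\Sigma_E=\sum_\pi X_\pi\ge1$. For $B\in\cF$ put
\[
\Sigma'_B=\Sigma_B-X_B,\qquad\Delta_B=\Sigma_B'^{-1}-\Sigma_B^{-1}.
\]
Then $0\le\Delta_B\le1$. Fix $t$ so large that $1-(1+t\sum_BP_{Z_B}\otimes1)^{-1}\ge P_Z/2$. Subject to $X_B\ge tP_{Z_B}$, minimize
\[
\sum_{B\in\cF}r_B^{-1}(\ln\det\Sigma_B-\ln\det\Sigma_B').
\]
Each term is nonnegative, and $\Sigma'_B$ involves only the $X_A$ with $A\subsetneq B$. So the sublevel sets are bounded and a minimizer exists. The choice of $t$ gives $P_Z\le2(1-\Sigma_{[k]}^{-1})$.

The gradient with respect to $X_A$ is
\[
\nabla_A=\Sigma_A^{-1}/r_A-\sum_{B\supsetneq A}M_{B,A}/r_B,\qquad M_{B,A}=\Tr_{B\setminus A}[\Delta_B(1\otimes\Sigma_{B\setminus A})]\ge0.
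\]
At the minimizer, $\nabla_A\ge0$ and $\Tr\nabla_A(X_A-tP_{Z_A})=0$. The first condition gives
\begin{equation}\label{eq:flat}
M_{B,A}\le(r_B/r_A)\Sigma_A^{-1}.
\end{equation}
Put $\ell_B=\Tr X_B\Sigma_B^{-1}=\Tr\Delta_B\Sigma'_B\ge\Tr\Delta_B$. We have $\Tr(tP_{Z_A}\Sigma_A^{-1})\le r_A$ and $X_A\otimes\Sigma_{B\setminus A}\le\Sigma_B'$. So the second condition gives $\ell_A/r_A\le1+\sum_{B\supsetneq A}\ell_B/r_B$. By downward induction, $\ell_A\le2^{|\cF|}r_A$.

\emph{Dilation.} Let $\cH_E$ be the orthogonal sum of copies of $V_E$, one for each packing of $E$. Define $J_E\colon V_E\to\cH_E$ by $J_Ev=(X_\pi^{1/2}v)_\pi$. Then $J_E^*J_E=\Sigma_E$, and $\Pi_E=J_E\Sigma_E^{-1}J_E^*$ is the projection onto $\im J_E$. For disjoint $E,E'$, the space $\cH_E\otimes\cH_{E'}$ is a sum of summands of $\cH_{E\cup E'}$. The corresponding part of $J_{E\cup E'}$ is $J_E\otimes J_{E'}$.

For $B\in\cF$ write $\cH_B=\cH_B'\oplus V_B$, where the last summand belongs to the packing $\{B\}$. Define $J_B'$ and $\Pi_B'$ by omitting that summand. Then $Q_B=(\Pi'_B\oplus1)-\Pi_B$ is a projection, and its compression to $\cH'_B$ is $J_B'\Delta_BJ_B'^*$. Let $Q_B$ act on $\cH_{[k]}$ as $Q_B\otimes1$ on $\cH_B\otimes\cH_{[k]\setminus B}$, and as zero on the other summands.

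The common kernel of the $Q_B$ is $\im J_{[k]}$. It contains this image because $Q_BJ_B=0$. Conversely, let $v$ lie in the common kernel. After subtracting $J_{[k]}v_\emptyset$ we have $v_\emptyset=0$. If $v\neq0$, choose $\pi$ with $v_\pi\ne0$ and $\sum_{B\in\pi}|B|^2$ minimal, and take $B\in\pi$. Consider the part of $v$ in $\cH_B\otimes V_{[k]\setminus B}$ that belongs to the packing $\pi\setminus\{B\}$ outside $B$. By minimality it equals $(0,v_\pi)$. As $Q_B$ kills it, it lies in the image of $J_B\otimes1$. This forces $v_\pi=0$, a contradiction.

\emph{Angles.} If $A\subsetneq B$, then $Q_A$ kills $\im J_B'\oplus V_B$, so $Q_AQ_B=0$. If $A$ and $B$ are disjoint, then $Q_AQ_B$ is the projection $Q_A\otimes Q_B\otimes1$.

Suppose that $A$ and $B$ cross. Put $a=A\setminus B$, $c=A\cap B$ and $b=B\setminus A$. The product $Q_AQ_B$ factors through $\cH_a\otimes\cH_c\otimes\cH_b\otimes\cH_{[k]\setminus(A\cup B)}$. Let $R$ be the compression of $Q_A$ to $\cH_a\otimes\cH_c$, and $R'$ that of $Q_B$ to $\cH_c\otimes\cH_b$. Then $\|Q_AQ_B\|=\|(R^{1/2}\otimes1)(1\otimes R'^{1/2})\|$.

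Insert an orthonormal basis of $\cH_c$ between the two factors. The product becomes $\sum_iK_i\otimes L_i^*$, where $\sum_iK_i^*K_i=\Tr_cR$ and $\sum_iL_i^*L_i=\Tr_cR'$. By \eqref{eq:flat}, $\Tr_cR=J_aM_{A,a}J_a^*\le r_A/r_a$, and likewise $\Tr_cR'\le r_B/r_b$. By Cauchy--Schwarz,
\[
\|Q_AQ_B\|^2\le\|\Tr_cR\|\,\|\Tr_cR'\|\le1/(4|\cF|^2).
\]

\emph{Gap.} We conclude with a standard estimate from the theory of spin chains \cite{FNW}. Any two projections satisfy $Q_AQ_B+Q_BQ_A\ge-\|Q_AQ_B\|(Q_A+Q_B)$. Use this for crossing pairs, and $Q_AQ_B\ge0$ for the others. Then $Q=\sum_BQ_B$ satisfies $Q^2\ge Q/2$, and hence $1-\Pi_{[k]}\le2Q$. Compressing to the summand of the empty packing gives $1-\Sigma_{[k]}^{-1}\le2\sum_B\Delta_B\otimes1$.
\end{proof}

\subsection{Dimensions of spaces of symmetric tensors}

Let $D=\dim V$, and let $\cS_n\subseteq V^{\otimes n}$ be the space of $\Sym_n$-invariants, so $\dim\cS_n\le(n+1)^D$. For $x\in\R^\cF$ put
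\[
L_n(x)=\operatorname{span}(\cS_n\cap\cD(2^{nx})),\qquad
W_n(x)=\operatorname{span}\{u\in\cS_n\mid\rk_Bu\le2^{nx_B}\text{ for some }B\in\cF\}.
\]
Clearly $W_n(x)\subseteq L_n(x)$.

Let $\psi$ be a uniformly random unit vector in $V$, and let $H_B(\psi)$ be the entropy of its reduced state on $V_B$. Let $\mathsf E(x)$ be the event that $H_B(\psi)<x_B$ for some $B\in\cF$. Call $x$ \emph{regular} if each event $H_B(\psi)=x_B$ has probability zero. This excludes only countably many values of each coordinate. Let $\Omega$ be the open set of those $x$ with $x_A+x_B<x_{A\setminus B}+x_{B\setminus A}$ for all crossing $A,B\in\cF$.

\begin{lemma}\label{lem:vol}
For every $x$, $\dim W_n(x)\ge(\Pr\mathsf E(x)-o(1))\dim\cS_n$. For every regular $x\in\Omega$, $\dim L_n(x)\le(\Pr\mathsf E(x)+o(1))\dim\cS_n$.
\end{lemma}

\begin{proof}
By Schur's lemma, $\dim L/\dim\cS_n=\mathbb E\|P_L\psi^{\otimes n}\|^2$ for every subspace $L\subseteq\cS_n$. If $H_B(\psi)<x_B$, then projecting $\psi^{\otimes n}$ onto a typical subspace of $V_B^{\otimes n}$ gives an element of $W_n(x)$ at distance $o(1)$. This proves the first claim.

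For the second, $L_n(x)$ lies in a space $Z$ as in Lemma~\ref{lem:op} with $r=(n+1)^D2^{nx}$. The hypothesis of that lemma holds for large $n$. Suppose $H_B(\psi)>x_B$ for all $B$. Since $\Delta_B\le1$ and $\Tr\Delta_B\le2^{nx_B+o(n)}$, typicality gives $\ang{\psi^{\otimes n},(\Delta_B\otimes1)\psi^{\otimes n}}\to0$. Hence $\|P_Z\psi^{\otimes n}\|\to0$, and dominated convergence applies.
\end{proof}

\subsection{The lower bound}

Fix $T\ne0$. Let $P^B_\lambda$ be the isotypic projection of $V_B^{\otimes n}$ for the Specht module $[\lambda]$, and let $H$ denote Shannon entropy. When $P^B_\lambda\ne0$, both its rank and $\dim[\lambda]$ equal $2^{nH(\lambda/n)}$ up to polynomial factors, and there are polynomially many such $\lambda$ (see \cite{CVZ}).

A \emph{certificate} for $x\in\R^\cF$ is a vector $\phi\in V^{\otimes n}$, for some $n\ge1$, such that $\ang{\phi,T^{\otimes n}}\ne0$ and $P_\lambda^B\phi=0$ whenever $H(\lambda/n)<x_B$. Let $\mathcal C$ be the closure of the set of vectors that have a certificate. It is downward closed and bounded above, and $T$ certifies $0\in\mathcal C$.

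If the restriction of $[\nu]$ contains $[\lambda]\otimes[\mu]$, then $\lambda+\mu$ dominates $\nu$. Entropy is concave and symmetric. So the tensor product of certificates for $x,x'$, of degrees $n,n'$, certifies $(nx+n'x')/(n+n')$. In particular $\mathcal C$ is convex. We record three facts.

\begin{enumerate}[label=(\alph*)]
\item \emph{If $x$ is interior to $\mathcal C$, then $T^{\otimes n}\notin W_n(x)$ for large $n$.} Products give certificates for some fixed $x+\eta$, $\eta>0$, in all large degrees. If $u\in\cS_n$, then $P_\lambda^Bu=0$ whenever $\dim[\lambda]>\rk_Bu$. So these certificates are orthogonal to $W_n(x)$.
\item \emph{If $x\notin\mathcal C$, then $T^{\otimes n}\in\cD(2^{n(x-\eta)})$ for some $\eta>0$ and all large $n$.} Choose $\eta$ with $x-2\eta\notin\mathcal C$. Then $T^{\otimes n}$ lies in the sum of the images of the $P_\lambda^B$ with $H(\lambda/n)<x_B-2\eta$.
\item \emph{For $\theta\in\Theta(\xi)$ we have $f_\theta(T)\le e^\theta(T)\le\sup_{x\in\mathcal C}\ang{\theta,x}$.} Here
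\[
e^\theta(T)=\sup\Bigl\{\sum_B\theta_BH(\lambda_B/n)\Bigm|\prod_{B\in\supp\theta}P^B_{\lambda_B}T^{\otimes n}\ne0\Bigr\}
\]
is the logarithmic upper quantum functional of \cite{CVZ}. The projections in the product commute. They split $T^{\otimes n}$ into polynomially many pieces with $\rk_\theta\le2^{ne^\theta(T)+o(n)}$. Each nonzero piece certifies its vector of entropies, extended by zero.
\end{enumerate}

The next lemma turns the dimension estimates into a statement about the single tensor $T$.

\begin{lemma}\label{lem:jet}
Let $x',x''\in\Omega$ be regular, and let $x=\min\{x',x''\}$. Suppose that $x$ is interior to $\mathcal C$ and that $\mathsf E(x')\cap\mathsf E(x'')=\mathsf E(x)$. Then for each $\eta>0$, only finitely many $m$ satisfy
\[
T^{\otimes m}\in\cD(2^{m(x'-\eta)})\cap\cD(2^{m(x''-\eta)}).
\]
\end{lemma}

\begin{proof}
Suppose there are infinitely many such $m$. Fix a small $\delta>0$, and put $d=\lfloor\delta m\rfloor$ and $n=m+d$. Identify $\bigoplus_n\cS_n$ with the symmetric algebra of $V$, and let $O=T^m\cdot\cS_d\subseteq\cS_n$. Then $\dim O=\dim\cS_d$, which is at least a fixed positive fraction of $\dim\cS_n$.

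Each element of $O$ is a sum of $\binom nd$ permuted copies of some $T^{\otimes m}\otimes v$. The flattening ranks of $v$ are at most $D^d$. For small $\delta$ we therefore have $O+W_n(x)\subseteq L_n(x')\cap L_n(x'')$. On the other hand, $L_n(x')+L_n(x'')$ contains $W_n(\max\{x',x''\})$. By Lemma~\ref{lem:vol} and inclusion--exclusion,
\[
\dim(L_n(x')\cap L_n(x''))\le(\Pr\mathsf E(x)+o(1))\dim\cS_n\le\dim W_n(x)+o(\dim\cS_n).
\]
So for large $m$ there is a nonzero $u\in O\cap W_n(x)$.

Write $u=T^{n-i}u_0$, where $i\le d$ and $T$ does not divide $u_0$. Choose $z\in V^*$ with $z(T)=0$ and $u_0(z)\ne0$. Contracting $i$ copies of $V$ with $z$ turns $u$ into a nonzero multiple of $T^{\otimes(n-i)}$. This operation preserves symmetry and multiplies flattening ranks by at most $D^i$. So $T^{\otimes(n-i)}\in W_{n-i}(x+O(\delta))$. For small $\delta$ this contradicts (a).
\end{proof}

\begin{theorem}\label{thm:super}
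Supermodular weightings are exact over $\C$.
\end{theorem}

\begin{proof}
Let $x\in\Omega$ lie on the boundary of $\mathcal C$. Let $\theta$ be an outer normal at $x$, scaled to be a distribution. We claim that $\supp\theta$ is laminar.

Suppose that $A,B\in\supp\theta$ cross. Take $\alpha>0$ small, and then $\eta>0$ much smaller. Let $x'$ be $x-\eta$ with coordinate $A$ raised by $\alpha$, and let $x''$ be $x-\eta$ with coordinate $B$ raised by $\alpha$. We can arrange that $x'$ and $x''$ are regular and lie in $\Omega\setminus\mathcal C$. Their minimum $x-\eta$ is interior to $\mathcal C$. A vector $\psi$ in $\mathsf E(x')\cap\mathsf E(x'')$ but not in $\mathsf E(x-\eta)$ would satisfy
\[
H_A+H_B<x_A+x_B+2\alpha-2\eta<x_{A\setminus B}+x_{B\setminus A}-2\eta\le H_{A\setminus B}+H_{B\setminus A}.
\]
Strong subadditivity \cite{LR} rules this out. So Lemma~\ref{lem:jet} applies, and it contradicts (b). This proves the claim.

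Now let $T,\gamma,\eps$ be as in Definition~\ref{def:exact}. Put $x_B=\gamma\xi_B-\eta|B|(k-|B|)$, with $\eta>0$ chosen so that $x$ is regular and $x>\gamma\xi-\eps/2$. For crossing $A,B$, this perturbation improves the inequality $\xi_A+\xi_B\le\xi_{A\setminus B}+\xi_{B\setminus A}$ by $2\eta|A\cap B|(k-|A\cup B|)>0$. So $x\in\Omega$.

Suppose $x$ is not interior to $\mathcal C$. Then some $x-s\in\Omega$ with $s\ge0$ is a boundary point. Its normal $\theta$ is laminar, and (c) gives $f_\theta(T)\le\ang{\theta,x}<\gamma\ang{\theta,\xi}$. This contradicts the hypothesis. So $x$ is interior, and Lemma~\ref{lem:jet} with $x'=x''=x$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:cvz}
Over $\C$ we have $f_\theta=e^\theta$ for all $\theta\in\Theta$.
\end{proposition}

\begin{proof}
Take $\cF=\supp\theta$, so that $\Omega=\R^\cF$. Suppose that $f_\theta(T)<\ang{\theta,x}$ for some regular interior point $x$ of $\mathcal C$. By Lemma~\ref{lem:basic}(ii), $T^{\otimes n}\in\cD(2^{n(x-\eta)})$ for some $\eta>0$ and all large $n$. This contradicts Lemma~\ref{lem:jet} with $x'=x''=x$. So both inequalities in (c) are equalities.
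\end{proof}

\section{Minimax correspondence}\label{sec:minimax}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first note that $\xi$ is exact over $K$. If $\xi$ is admissible, pass to $\overline K$ and use Corollary~\ref{cor:adm} and Lemma~\ref{lem:basic}(iv). In the supermodular case, embed the field generated by the entries of $T$ in $\C$. By the Nullstellensatz, a decomposition over $K$ yields one over $\C$, and Theorem~\ref{thm:super} applies.

Let $\gamma=\min_{\theta\in\Theta(\xi)}f_\theta(T)/\ang{\theta,\xi}$. By Lemma~\ref{lem:basic}(iii), this minimum exists and $f_\theta(T)\ge\gamma\ang{\theta,\xi}$ for all $\theta\in\Theta$. Exactness gives $\liminf_n\PR_\xi(T^{\otimes n})^{1/n}\ge2^\gamma$. Lemma~\ref{lem:basic}(v) gives $G_\xi(T)\le2^\gamma$. This proves \eqref{eq:main}.

For the converse, by Lemma~\ref{lem:basic}(v) it suffices to find one $\xi$ with $G_\xi(T)^{\ang{\theta,\xi}}\ge F_\theta(T)$. Take $x$ from Lemma~\ref{lem:support} with $\tau=\supp\theta$. If $x=0$, then $F_\theta(T)=1$ and any $\xi$ works. Otherwise put $\xi=x/\max_bx_b$, which is admissible. By \eqref{eq:main}, $\log G_\xi(T)\ge\max_bx_b$. Hence $\ang{\theta,\xi}\log G_\xi(T)\ge\ang{\theta,x}=f_\theta(T)$.
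\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pr}]
The formula for $\PR$ is \eqref{eq:main} with $\xi=1$. The stated properties follow from Theorem~\ref{thm:spectral} and Lemma~\ref{lem:basic}(iv). Over algebraically closed fields, $\mathrm{GR}\le\PR\le O_k(\mathrm{GR})$ \cite{CM}. Over a fixed finite field, $\mathrm{AR}\le\PR$ \cite{Lov}, and $\PR$ exceeds $\mathrm{AR}$ by at most a factor polylogarithmic in $2+\mathrm{AR}$ \cite{MZ}. These factors disappear on taking $n$th roots.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Suppose that $A,B\in\cF$ violate uncrossability. They divide the legs into four cells, and some cell of each opposite pair is missing from $\cF$. After renaming cuts and sides, the cells are $p,q,s,t$, with $A=p\cup q$, $B=p\cup s$ and $s,t\notin\cF$.

Choose one leg in each cell, and write $\ang N_{pq}$ for the unit tensor on the chosen legs of $p$ and $q$. Let $R$ be the product of the $\ang N_E$ over the cells $E$ with $|E|\ge2$. Put
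\[
T_A=R\otimes\ang N_{pq},\qquad T_B=R\otimes\ang N_{ps}\otimes\ang N_{qt},\qquad T=T_A\oplus T_B .
\]
Each $\theta\in\Theta(\xi)$ vanishes on $A$ or on $B$. By \eqref{eq:unit}, $F_\theta(T_A)\ge N$ in the first case and $F_\theta(T_B)\ge N$ in the second. So the right side of \eqref{eq:main} is at least $N$. However, a summand of $T^{\otimes n}$ with $i$ factors $T_A$ has $\rk_A=N^{2(n-i)}$ and $\rk_B=N^i$. So $G_\xi(T)\le2N^{2/3}$, which is less than $N$ when $N>8$.

For $k\le3$ every family is laminar. Let $k=4$, and let $\cF$ be uncrossable but not laminar. If $\cF$ contains exactly two non-singleton cuts, then it consists of all cuts separating some pair of legs, possibly with further singletons. If it contains all three, then it contains at least three singletons. It then consists of all cuts separating some triple of legs, possibly with the fourth singleton. In each case $\xi$ is constructible.
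\end{proof}

\appendix

\section{Large quotients of tensor powers}\label{app}

We prove Proposition~\ref{prop:large}. Using Steinberg modules in place of complete reducibility goes back to Haboush \cite{Hab}. They were applied to slice rank in \cite{Bar,YG}. Let $d=\dim W$.

\begin{lemma}\label{lem:embed}
There is $a_0=O(\sqrt n)$ such that $W^{\otimes n}$ embeds $\Sym_n$-equivariantly in a direct sum of $2^{O(\sqrt n)}$ modules, each of which is an $\Sym_{n+a}$-module of length $2^{O(\sqrt n)}$ for some $a\le a_0$.
\end{lemma}

\begin{proof}
In characteristic zero, or if $d\le1$, the module $W^{\otimes n}$ itself has polynomial length. Otherwise let $p$ be the characteristic, and choose $q=p^e$ with $\sqrt n<q\le p\sqrt n$. Let $G=\mathrm{SL}(W)$, with fundamental weights $\varpi_i$ and $\rho=\sum_i\varpi_i$. Write $L(\nu)$ and $T(\nu)$ for the simple and the indecomposable tilting module of highest weight $\nu$. The Steinberg module $\mathrm{St}=L((q-1)\rho)$ has dimension $q^{\binom d2}$. We use the following facts.
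\begin{itemize}
\item The modules $L((q-1)\rho+q\nu)$, with $\nu$ dominant, are the simple modules of a union of blocks \cite[II.10.5]{Jan}. Let $\sigma$ be the natural projection of a $G$-module onto its part in these blocks.
\item Tensor products of exterior powers of $W$ are tilting, and $T((q-1)\rho+q\nu)\cong\mathrm{St}\otimes T(\nu)^{[e]}$, where $[e]$ is the Frobenius twist \cite[Part II, Chapter E, in particular E.9]{Jan}.
\item The map $K\Sym_N\to\operatorname{End}_G(W^{\otimes N})$ is surjective \cite{DP}.
\end{itemize}

Put $a_0=qd^2$. Map $v\in W^{\otimes n}$ to the tuple of all $\sigma(v\otimes y)\in\sigma W^{\otimes(n+a)}$, where $0\le a\le a_0$ and $y$ runs over a basis of $W^{\otimes a}$. This map is $\Sym_n$-equivariant, and its kernel is a $G$-submodule.

Suppose the kernel contains some $L(\mu)$. Choose $\mu'=\sum_ia_i\varpi_i$ with $0\le a_i<q$ so that $\mu+\mu'=(q-1)\rho+q\nu$ with $\nu$ dominant. Let $a=\sum_iia_i\le a_0$. Then $L(\mu')$ is a composition factor of $\bigotimes_i(\Lambda^iW)^{\otimes a_i}$, and hence of $W^{\otimes a}$. So $L(\mu+\mu')$ is a composition factor of $L(\mu)\otimes W^{\otimes a}$, and $\sigma$ does not kill this module. This contradiction shows that the map is injective.

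Let $N=n+a$. By the third fact, the length of $\sigma W^{\otimes N}$ over $\Sym_N$ is the sum of the dimensions of its pairwise non-isomorphic indecomposable $G$-summands. There are at most $(N+1)^d$ of these. Each has the form $\mathrm{St}\otimes T(\nu)^{[e]}$, where $T(\nu)$ is a summand of a product of at most $N/q$ exterior powers. So each has dimension at most $q^{\binom d2}2^{dN/q}=2^{O(\sqrt n)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Let $\ell=2^{O(\sqrt n\log(n+1))}$ bound the number of summands in Lemma~\ref{lem:embed}, their lengths, and the indices $[\Sym_{n+a}:\Sym_n]$. In each summand $M$, let $M_0$ be the largest submodule whose composition factors all have dimension less than $\ell^3s$. The preimage of $\bigoplus M_0$ in $W^{\otimes n}$ has dimension at most $\ell^5s$. The quotient by it embeds in $\bigoplus M/M_0$.

The socle of $M/M_0$ is a sum of at most $\ell$ simple modules $E$, each of dimension at least $\ell^3s$. The module $M/M_0$ embeds in the sum of their injective hulls. Since $K$ is algebraically closed, all this persists under field extension. For an $\Sym_n$-module $X$ over any extension field, Frobenius reciprocity gives
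\[
\dim\Hom_{\Sym_n}(X,M/M_0)\le\sum_E[\operatorname{Ind}X:E]\le\ell\cdot\frac{\ell\dim X}{\ell^3s}.
\]
Summing over the at most $\ell$ summands shows that the quotient is $s$-large. Take $\beta_n=\ell^5$.
\end{proof}

\end{document}
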